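\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\operatorname{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\csch}{\operatorname{csch}}
\newcommand{\score}{\operatorname{score}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\T}{\mathsf{T}}

\title{Private Estimation of Gaussian Covariance Matrices\\ to Within Any Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many samples an $(\eps,\delta)$-differentially private mechanism needs to approximate the covariance matrix of a $d$-dimensional Gaussian within a multiplicative factor $K$. For $K$ between a constant and $e^{\Theta(\sqrt d)}$, the answer is $d^{3/2}/(\eps\ln K)$. A polynomial factor is therefore essentially as costly as a constant one, while a factor $e^{\sqrt d}$ is attainable from $\tilde O(d/\eps)$ samples in polynomial time. The same rate governs private PCA with relative error. The lower bound is a fingerprinting argument on the curved space of positive definite matrices, and the mechanism is a noisy block Gram--Schmidt process.
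\end{abstract}

\noindent\textbf{Keywords:} differential privacy, fingerprinting, preconditioning, covariance estimation, PCA

\section{Introduction}

Differential privacy (DP) asks that the outcome of an analysis depend very little on any one record \citep{DMNS06}. A mechanism $\cM$ is $(\eps,\delta)$-DP if $\Pr[\cM(X)\in E]\le e^\eps\Pr[\cM(X')\in E]+\delta$ for every event $E$ and all \emph{neighbors} $X,X'$, that is, inputs differing in one sample. A basic question is how many samples this constraint costs.

Private algorithms for samples from $\cN(0,\Sigma)$ commonly begin by finding a \emph{preconditioner}: a matrix $Q$ with
\[
K^{-1}\Sigma~\preceq~Q~\preceq~K\Sigma .
\]
We call such a $Q$ a \emph{$K$-approximation} of $\Sigma$. Without privacy, $O(d)$ samples give $K=2$. With privacy, there are two regimes.
\begin{itemize}
\item \emph{Fine regime:} $K=1+\alpha$, with $\alpha$ below a small constant. The cost of privacy is $\tilde\Theta(d^{3/2}/\eps\alpha)$ samples \citep{KLSU19,BHS23,KMS22,Nar23}. For error $\alpha$ in Frobenius norm the lower bound is $\Omega(d^2/\eps\alpha)$, which \citet{PH24} prove for $\alpha$ up to order $\sqrt d$.
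\item \emph{Coarse regime:} $K$ is large, for example polynomial in $d$. The hard instances behind the bounds above have constant condition number, so those bounds say nothing here. Conversely, we know of no earlier private mechanism that attains any finite $K$ for arbitrary $\Sigma$ with $o(d^{3/2})$ samples.
\end{itemize}
Coarse estimates are often all that an algorithm needs, since its later stages pay only logarithmically in $K$ \citep{KLSU19,HKMN23,AMN24}. There are also reasons to expect them to be cheap. With $\tilde O(d)$ samples one can privately estimate a mean in the norm defined by the unknown covariance \citep{BGSUZ21}, or recover an eigenspace separated by a polynomial gap \citep{SS21}. We show that this expectation is wrong for every polynomial $K$, and we find the point at which it becomes right.

\subsection{Our contributions}

Let $n^*(d,K,\eps,\delta)$ be the least $n$ for which some $(\eps,\delta)$-DP mechanism, given $n$ samples from any $\cN(0,\Sigma)$ with $\Sigma\succ0$, outputs a $K$-approximation of $\Sigma$ with probability at least $2/3$.

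\begin{theorem}[Main Theorem]\label{thm:main}
Let $\eps\in(0,1]$, $0<\delta\le\eps/d$, and $36\le K\le e^{\sqrt d/24}$. Then
\[
\frac{d^{3/2}}{\eps\ln K}~\lesssim~n^*(d,K,\eps,\delta)~\lesssim~\frac{d^{3/2}}{\eps\ln K}\cdot\ln^4\frac d\delta .
\]
\end{theorem}

In other words, for $n$ between $\tilde O(d/\eps)$ and $d^{3/2}/\eps$, the best private preconditioner is off by a factor $\exp\big(\tilde\Theta(d^{3/2}/\eps n)\big)$. Each half of the theorem holds in a stronger form. The lower bound needs accuracy in only half of the directions, and only for matrices of condition number $K^{O(1)}$.

\begin{theorem}[Lower Bound]\label{thm:lower}
Let $0<R\le\sqrt d/24$, $\eps\in(0,1]$, and $\delta\le\eps/((1+R)\sqrt d)$. Let $\cM$ be an $(\eps,\delta)$-DP mechanism that maps $n$ samples to a positive definite matrix. Suppose that whenever $e^{-640R}I\preceq\Sigma\preceq e^{640R}I$, with probability at least $2/3$ at least half of the eigenvalues of $\cM(X)^{-1}\Sigma$ lie in $[e^{-R},e^R]$. Then
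\[
n~\ge~\frac{d^{3/2}}{13000\,\eps R}.
\]
\end{theorem}

The mechanism is efficient\footnote{Running times count exact operations of linear algebra and draws of Gaussian and Laplace variables. An unknown mean can be removed by taking differences of pairs of samples.} and needs no prior bound on $\Sigma$.

\begin{theorem}[Mechanism]\label{thm:upper}
For every integer $B\in[1,d]$, $\eps\in(0,1]$ and $\delta\in(0,1)$, there is a polynomial-time $(\eps,\delta)$-DP mechanism that uses
\[
O\Big(\Big(d+\frac{d^{3/2}}B\Big)\frac{\ln^3(6d/\delta)}\eps\Big)
\]
samples from any $\cN(0,\Sigma)$ with $\Sigma\succ0$ and outputs a $(36B)^B$-approximation of $\Sigma$ with probability at least $1-\delta-1/(10d)$.
\end{theorem}

Together, these two theorems settle three further problems (see Appendix~\ref{app:cor}).

\begin{corollary}\label{cor:apps}
Let $\eps\in(0,1]$ and $0<\delta\le\eps/d$. There is a constant $c>0$ such that the following sample complexities hold under $(\eps,\delta)$-DP, up to factors polylogarithmic in $d/\delta$.
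\begin{enumerate}
\item[(a)] \emph{PCA with relative error.} Given $r<d$, output with probability $1-c$ a rank-$r$ orthogonal projection $\Pi$ with $\tr((I-\Pi)\Sigma)\le K\sum_{i>r}\lambda_i(\Sigma)$. For $36^2\le K\le e^{c\sqrt d}$ and the hardest $r$, this takes $d^{3/2}/(\eps\ln K)$ samples.
\item[(b)] \emph{Fisher--Rao distance.} Output with probability $2/3$ a matrix $Q$ with $\|\ln(Q^{-1/2}\Sigma Q^{-1/2})\|_F\le\alpha$. For $4\sqrt d\le\alpha\le d/34$, this takes $d^2/\eps\alpha$ samples.
\item[(c)] \emph{KL divergence.} Output with probability $2/3$ a matrix $Q$ with $\mathrm{KL}(\cN(0,\Sigma)\,\|\,\cN(0,Q))\le\alpha d$. For $4\le\alpha\le\sqrt d/120$, this takes $d^{3/2}/\eps\alpha$ samples.
\end{enumerate}
\end{corollary}

Part (a) shows that a polynomial approximation factor, unlike a polynomial eigenvalue gap, saves only logarithmic factors in private PCA. Part (b) shows that the rate of \citet{PH24} continues far beyond $\alpha=\sqrt d$ once the error is measured in an affine-invariant way.

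For $K>e^{\sqrt d/24}$, Theorem~\ref{thm:upper} uses $\tilde O(d/\eps)$ samples, and $d$ samples are necessary even without privacy (Appendix~\ref{app:cor}). So for constant $\eps$ the answer is $\tilde\Theta(d+d^{3/2}/\ln K)$ for every $K\ge36$. We do not determine the dependence on $\eps$ for $K>e^{\sqrt d/24}$, and we have not optimized the logarithmic factors.

\subsection{Related Work}

\paragraph{Covariance Matrix Estimation.}
\citet{KLSU19} introduced private preconditioning for matrices with bounded condition number. \citet{BHS23} removed that assumption while keeping $\tilde O(d^{3/2})$ samples. Our mechanism borrows their ladder of outlier thresholds, the Gaussian sampling mechanism of \citet{AKTVZ23}, and propose-test-release \citep{DL09}. Its new ingredients are a filter on blockwise residuals and a recursion in which errors are allowed to compound. Recent lower bounds for sparse covariance matrices \citep{KPST26} and for means under unknown covariance \citep{GLSUZ26} concern different questions.

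\paragraph{Weak Accuracy and PCA.}
\citet{DTTZ14} proved lower bounds for PCA with additive error. \citet{PTU24} and \citet{Tsf24} extended fingerprinting to weak accuracy guarantees and to subspace estimation. Their lower bounds decay polynomially in the approximation factor or the eigenvalue gap, whereas ours decays logarithmically.

\paragraph{Fingerprinting Techniques.}
Fingerprinting was brought to DP by \citet{BUV14} and simplified by \citet{DSSUV15}. \citet{CWZ23} expressed it through the score function. \citet{PH24} used Stokes' theorem, in the form of the Stein--Haff identity, to handle a Wishart prior, and proposed this as a general method. \citet{LT24} developed it for exponential families. Our argument starts from that proposal.

\paragraph{Geometric Ingredients.}
Theorem~\ref{thm:framework} is a relative of the van Trees inequality \citep{GL95}, which has been studied on manifolds \citep{Jup10} and under privacy \citep{CCV24}. The use of ground states as priors is classical \citep{Bic81}. The identities behind Lemma~\ref{lem:formula} are those that connect symmetric spaces with Calogero--Sutherland systems \citep{OP83}.

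\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. Eigenvalues $\lambda_i(\cdot)$ are listed in non-increasing order. The input is $X=(x_1,\dots,x_n)$, and $p(\cdot\mid\Sigma)$ is the density of one sample. For $\Sigma,Q\succ0$, let $\mu_1,\dots,\mu_d$ be the logarithms of the eigenvalues of $Q^{-1}\Sigma$, and put $\mu_{ij}=\mu_i-\mu_j$. Standard facts are collected in Appendix~\ref{app:background}.

\section{DP Lower Bounds via Potentials}\label{sec:framework}

A fingerprinting argument draws the parameter from a prior and studies a statistic that measures the correlation between a sample and the output. Accuracy forces this statistic to be large, and privacy forces it to be small. We build the statistic from two potentials, one for the prior and one for the output.

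For the moment, let $\Sigma$ range over any complete Riemannian manifold, with gradient $\nabla$, Laplacian $\Delta$ and norm $|\cdot|$. Let $p(x\mid\Sigma)$ be positive and smooth in $\Sigma$. Draw $\Sigma$ from a density proportional to $e^{-F_0}$ with respect to the volume measure, where $F_0$ is smooth. Attach a smooth function $F_Q$ to each possible output $Q$, and define
\begin{equation}\label{eq:stat}
W_Q=\nabla F_Q-\nabla F_0,\qquad
\cA(x,Q)=-\langle W_Q,\nabla\ln p(x\mid\Sigma)\rangle,\qquad
\cG F=2\Delta F-|\nabla F|^2 .
\end{equation}
Everything is evaluated at the true $\Sigma$. In a flat space, the choice $F_Q=F_0+\frac12|\Sigma-Q|^2$ gives the score attack of \citet{CWZ23}.

\begin{theorem}[Framework]\label{thm:framework}
Let $Q=\cM(X)$. If $|\nabla F_Q|^2$, $|\nabla F_0|^2$, $\Delta F_Q$, $\Delta F_0$ and each $\cA(x_i,Q)$ are integrable, then
\[
2\sum_{i=1}^n\E[\cA(x_i,Q)]~=~\E|W_Q|^2+\E[\cG F_Q]-\E[\cG F_0].
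\]
\end{theorem}
\begin{proof}
Fix $X$ and $Q$, and let $h(\Sigma)=e^{-F_0(\Sigma)}\prod_ip(x_i\mid\Sigma)$. Then
\[
\dv(hW_Q)=h\cdot\Big(\dv W_Q-\langle W_Q,\nabla F_0\rangle-\sum_i\cA(x_i,Q)\Big).
\]
By Fubini's theorem, the field $hW_Q$ and its divergence are integrable for almost every $(X,Q)$. The divergence then integrates to zero (Fact~\ref{fact:stokes}). Given $X$, the law of $Q$ does not depend on $\Sigma$, so integrating over $(X,Q)$ gives
\[
\sum_i\E[\cA(x_i,Q)]=\E[\dv W_Q-\langle W_Q,\nabla F_0\rangle].
\]
Finally, expanding the square shows that $2\dv W_Q-2\langle W_Q,\nabla F_0\rangle-|W_Q|^2=\cG F_Q-\cG F_0$.
\end{proof}

\subsection{Proof Overview}

We use the affine-invariant metric on positive definite matrices. Volume grows exponentially in this metric, and as a result even a very diffuse prior has Fisher information of order $d^3$. The signal we seek is only $d^3/R^2$. For large $R$ we therefore cannot afford to bound the contribution of the prior by Cauchy--Schwarz, as \citet{PH24} do.

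Instead, we choose potentials for which both $\cG F_Q$ and $\cG F_0$ equal $d(d^2-1)/12$ plus a remainder. The large terms then cancel exactly in Theorem~\ref{thm:framework}. The remainder measures how tightly the numbers $\mu_i$ are packed. Two estimates complete the argument.
\begin{itemize}
\item \emph{A lower bound} (Lemma~\ref{lem:LB}): accuracy packs $d/2$ of the $\mu_i$ into $[-R,R]$, which produces a remainder of order $d^3/R^2$.
\item \emph{An upper bound} (Lemma~\ref{lem:UB}): privacy limits the total statistic to about $n\eps(\E|W_Q|^2)^{1/2}$.
\end{itemize}
We never need to estimate $\E|W_Q|^2$, because it appears on both sides.

\subsection{Distribution on $\Sigma$}\label{sec:prior}

\paragraph{The metric.}
At $\Sigma\succ0$, represent a tangent vector $U$ by the symmetric matrix $\bar U=\Sigma^{-1/2}U\Sigma^{-1/2}$, and let $\langle U,V\rangle=\tr(\bar U\bar V)$. This metric is complete, and each map $\Sigma\mapsto g\Sigma g^\T$ with $g$ invertible is an isometry. Writing $z=\Sigma^{-1/2}x$, the Gaussian score satisfies
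\begin{equation}\label{eq:score}
\langle U,\nabla\ln p(x\mid\Sigma)\rangle=\tfrac12\big(z^\T\bar Uz-\tr\bar U\big).
\end{equation}
For fixed $U$ and $x\sim\cN(0,\Sigma)$, this has mean zero and variance $|U|^2/2$.

\paragraph{The potentials.}
For a real-analytic $\Psi\colon\mathbb R\to\mathbb R$ and $Q\succ0$, let
\begin{equation}\label{eq:potential}
F_{Q,\Psi}(\Sigma)=\sum_{i<j}\ln\frac{\sinh(\mu_{ij}/2)}{\mu_{ij}/2}+\sum_i\Psi(\mu_i).
\end{equation}
This is smooth in $\Sigma$. Indeed, with $M=\ln(Q^{-1/2}\Sigma Q^{-1/2})$, the two sums are traces of real-analytic functions of $M\otimes I-I\otimes M$ and of $M$. We set
\[
\gamma=\frac d{6400R^2},\qquad\rho=\frac d{40R},
\]
and take
\[
F_0=F_{I,\Psi_0}\ \text{ with }\ \Psi_0(t)=\gamma t^2/2,\qquad
F_Q=F_{Q,\Psi_1}\ \text{ with }\ \Psi_1(t)=\rho R\ln\cosh(t/R).
\]

\paragraph{The prior.}
Let $G$ be a $d\times d$ standard Gaussian matrix, and let
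\begin{equation}\label{eq:prior}
\Sigma=e^H,\qquad H=\frac{G+G^\T}{2\sqrt\gamma}.
\end{equation}
The density of $H$ is proportional to $e^{-\gamma\|H\|_F^2/2}$. By Fact~\ref{fact:polar}, the density of $\Sigma$ with respect to the volume measure is therefore proportional to $e^{-F_0}$. We have $\E\|H\|_F^2=d(d+1)/2\gamma$. Also $\E\|H\|\le2\sqrt{d/\gamma}=160R$ by Fact~\ref{fact:gauss}, so Markov's inequality gives
\begin{equation}\label{eq:range}
\Pr[\,\|H\|\le640R\,]\ge3/4 .
\end{equation}

Call $Q$ \emph{$R$-accurate} if $|\mu_i|\le R$ for at least $d/2$ indices $i$. In the next two lemmas, $\Sigma$ is drawn as in \eqref{eq:prior} and $Q=\cM(X)$.

\begin{lemma}[Main Lower Bound]\label{lem:LB}
If $R\le\sqrt d/24$ and $Q$ is $R$-accurate with probability at least $1/2$, then
\[
2\sum_{i=1}^n\E[\cA(x_i,Q)]~\ge~\E|W_Q|^2+\frac{d^3}{3200R^2}.
\]
\end{lemma}

\begin{lemma}[Main Upper Bound]\label{lem:UB}
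If $\cM$ is $(\eps,\delta)$-DP with $\eps\le1$, then
\[
\sum_{i=1}^n\E[\cA(x_i,Q)]~\le~2n\eps\big(\E|W_Q|^2\big)^{1/2}+2n\delta d^2\,\frac{1+R}R .
\]
\end{lemma}

\subsection{Completing the proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:avg}
Let $R,\eps,\delta$ be as in Theorem~\ref{thm:lower}, and draw $\Sigma$ as in \eqref{eq:prior}. If an $(\eps,\delta)$-DP mechanism is $R$-accurate with probability at least $1/2$, then $n\ge d^{3/2}/(13000\eps R)$.
\end{proposition}
\begin{proof}
Let $w=(\E|W_Q|^2)^{1/2}$. The two lemmas and the assumption on $\delta$ give
\[
\frac{d^3}{3200R^2}~\le~4n\eps w-w^2+\frac{4n\eps d^{3/2}}R~\le~4n^2\eps^2+\frac{4n\eps d^{3/2}}R .
\]
Thus $u=n\eps R/d^{3/2}$ satisfies $4u^2+4u\ge1/3200$, which forces $u\ge1/13000$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By \eqref{eq:range}, the mechanism is $R$-accurate under the prior with probability at least $\frac34\cdot\frac23=\frac12$. Apply Proposition~\ref{prop:avg}.
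\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, apply Theorem~\ref{thm:lower} with $R=\ln K$, noting that $1+R\le\sqrt d$. For the upper bound, apply Theorem~\ref{thm:upper} with the largest $B$ such that $(36B)^B\le K$. Then $B\le\sqrt d$ and $\ln K<(B+1)\ln(36(B+1))\lesssim B\ln d$.
\end{proof}

\section{Lower Bound on the Correlation Statistics via the Radial Laplacian}

This section proves Lemma~\ref{lem:LB}. The first sum in \eqref{eq:potential} is chosen so that $\cG F$ has a closed form. Let
\[
\kappa(t)=\frac1{t^2}-\frac1{4\sinh^2(t/2)} .
\]
We use the elementary bounds $0\le\kappa(t)\le1/12$ and $|\frac12\coth(t/2)-1/t|\le\frac12$.

\begin{lemma}\label{lem:formula}
Let $F=F_{Q,\Psi}$ and $\psi=\Psi'$. Then $\|\overline{\nabla F}\|\le d/2+\max_i|\psi(\mu_i)|$. Wherever the $\mu_i$ are distinct,
\[
\cG F=\frac{d(d^2-1)}{12}+\sum_{i\ne j}\kappa(\mu_{ij})+\sum_{i\ne j}\frac{\psi(\mu_i)-\psi(\mu_j)}{\mu_{ij}}+\sum_i\big(2\psi'(\mu_i)-\psi(\mu_i)^2\big).
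\]
\end{lemma}
\begin{proof}
After an isometry we may assume $Q=I$. By continuity we may assume the $\mu_i$ are distinct. Let $f(\mu)$ be the right-hand side of \eqref{eq:potential}, and put
\[
a_i=\frac12\sum_{j\ne i}\coth\frac{\mu_{ij}}2,\qquad r_i=\sum_{j\ne i}\frac1{\mu_{ij}},\qquad h_i=r_i-\psi(\mu_i).
\]
Then $\partial_if=a_i-h_i$. By Fact~\ref{fact:polar} these numbers are the eigenvalues of $\overline{\nabla F}$, which proves the first claim. The same fact gives $\Delta F=\sum_i(\partial_i^2f+a_i\partial_if)$. Hence
\begin{equation}\label{eq:split}
\cG F=\sum_i\big(2\partial_ia_i+a_i^2\big)-\sum_i\big(2\partial_ih_i+h_i^2\big).
\end{equation}

For distinct $x,y,z$, the addition formula for $\coth$ gives
\[
\coth(x-y)\coth(x-z)+\coth(y-x)\coth(y-z)+\coth(z-x)\coth(z-y)=1 .
\]
So the cross terms in $\sum_ia_i^2$ add up to $\frac14\cdot2\binom d3$. Since $\coth^2=1+\csch^2$,
\[
\sum_ia_i^2=\frac{d(d^2-1)}{12}+\frac14\sum_{i\ne j}\csch^2\frac{\mu_{ij}}2,
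\qquad
\sum_i2\partial_ia_i=-\frac12\sum_{i\ne j}\csch^2\frac{\mu_{ij}}2 .
\]
With $1/t$ in place of $\coth t$, the three-term sum is $0$. Therefore $\sum_ir_i^2=\sum_{i\ne j}\mu_{ij}^{-2}=-\sum_i\partial_ir_i$. Also $2\sum_ir_i\psi(\mu_i)=\sum_{i\ne j}(\psi(\mu_i)-\psi(\mu_j))/\mu_{ij}$. It follows that
\[
\sum_i\big(2\partial_ih_i+h_i^2\big)=-\sum_{i\ne j}\frac1{\mu_{ij}^2}-\sum_{i\ne j}\frac{\psi(\mu_i)-\psi(\mu_j)}{\mu_{ij}}-\sum_i\big(2\psi'(\mu_i)-\psi(\mu_i)^2\big).
\]
Substituting into \eqref{eq:split} finishes the proof.
\end{proof}

We have $\Psi_1'(t)=\rho\tanh(t/R)$ and $\Psi_0'(t)=\gamma t$. The first claim of the lemma and \eqref{eq:score} therefore give, for every $Q$,
\begin{equation}\label{eq:envelope}
|\cA(x,Q)|~\le~T(\Sigma,x):=\tfrac12\big(d+\rho+\gamma\|H\|\big)\big(|\Sigma^{-1/2}x|^2+d\big).
\end{equation}
The lemma also shows that $|\nabla F_Q|$ and $\Delta F_Q=\frac12(\cG F_Q+|\nabla F_Q|^2)$ are bounded uniformly in $\Sigma$ and $Q$. The corresponding quantities for $F_0$ grow polynomially in $\|H\|$. So the hypotheses of Theorem~\ref{thm:framework} hold.

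\begin{proof}[Proof of Lemma~\ref{lem:LB}]
Let $c_d=d(d^2-1)/12$. For the prior, Lemma~\ref{lem:formula} gives
\[
\E[\cG F_0]~\le~c_d+\frac{d^2}{12}+\gamma d(d+1)-\gamma^2\E\|H\|_F^2~\le~c_d+\frac{d^2}{12}+\gamma d^2~\le~c_d+\frac{d^3}{3200R^2}.
\]
The last step uses $R^2\le d/576$.

For the output, $\psi(t)=\rho\tanh(t/R)$ is increasing and bounded by $\rho$, and $\psi'\ge0.4\rho/R$ on $[-R,R]$. Let $N$ be the number of indices with $|\mu_i|\le R$. Discarding nonnegative terms in Lemma~\ref{lem:formula} gives $\cG F_Q\ge c_d+0.4\rho N^2/R-d\rho^2$. By assumption $\E N^2\ge d^2/8$, so
\[
\E[\cG F_Q]~\ge~c_d+\frac{d^3}{800R^2}-\frac{d^3}{1600R^2}~=~c_d+\frac{d^3}{1600R^2}.
\]
Subtract the two bounds and apply Theorem~\ref{thm:framework}.
\end{proof}

\section{Upper Bound on the Correlation Statistics}

This step is the usual replacement argument of \citet{DSSUV15}.

\begin{proof}[Proof of Lemma~\ref{lem:UB}]
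Fix $i$. Let $X'$ be $X$ with $x_i$ replaced by a fresh sample, and let $Q'=\cM(X')$. Condition on $\Sigma,X,X'$. By \eqref{eq:envelope}, the function $\varphi=\cA(x_i,\cdot)$ is bounded by $T=T(\Sigma,x_i)$. Integrating the definition of privacy over the level sets of its positive and negative parts gives
\[
\E\varphi_+(Q)\le e^\eps\E\varphi_+(Q')+\delta T,\qquad
\E\varphi_-(Q)\ge e^{-\eps}\E\varphi_-(Q')-\delta T .
\]
Subtract, remove the conditioning, and use $1-e^{-\eps}\le e^\eps-1\le2\eps$:
\[
\E[\cA(x_i,Q)]~\le~\E[\cA(x_i,Q')]+2\eps\E|\cA(x_i,Q')|+2\delta\E T .
\]
Given $\Sigma$, the sample $x_i$ is independent of $Q'$, and $Q'$ has the same law as $Q$. By \eqref{eq:score}, $\cA(x_i,Q')$ therefore has mean zero and second moment $\frac12\E|W_Q|^2$. Finally,
\[
\E T=d\big(d+\rho+\gamma\E\|H\|\big)\le d^2\Big(1+\frac1{20R}\Big)\le d^2\,\frac{1+R}R .
\]
Summing over $i$ proves the lemma.
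\end{proof}

\section{A Matching Mechanism via Block Gram--Schmidt}\label{sec:mech}

This section proves Theorem~\ref{thm:upper}. Split the coordinates into $B$ nonempty consecutive blocks of size at most $b=\lceil d/B\rceil$. We release, one block at a time, the conditional covariance of the block and its regression on the earlier blocks.

Each conditional covariance costs about $b^{3/2}$ samples, so by composition all of them cost $\sqrt B\,b^{3/2}\approx d^{3/2}/B$. The regression coefficients hold most of the $d^2$ parameters, and at this sample size they need noise about $B$ times too large. We accept that noise. It multiplies the error by $O(B)$ once per block.

\subsection{Stability and release}

Subscripts $a$, ${<}a$ and ${\le}a$ select blocks. For $A\succ0$, define
\[
\beta_a=A_{a,<a}A_{<a}^{-1},\qquad S_a=A_{aa}-\beta_aA_{<a,a},\qquad e_a(x)=\big|S_a^{-1/2}(x_a-\beta_ax_{<a})\big| .
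\]
Write $|x_{\le a}|_A^2=x_{\le a}^\T A_{\le a}^{-1}x_{\le a}$, which equals $\sum_{c\le a}e_c(x)^2$. Let $\nu_A(x)=\max_ae_a(x)$, so that $|x|_A\le\sqrt B\,\nu_A(x)$. For a second matrix $A'$, with corresponding $\beta_a'$ and $S_a'$, let
\[
D_a(A,A')=\big\|S_a^{-1/2}(S_a'-S_a)S_a^{-1/2}\big\|_F,\qquad
V_a(A,A')=\big\|S_a^{-1/2}(\beta_a'-\beta_a)A_{<a}^{1/2}\big\|_F .
\]
We say $A'$ is \emph{$\tau$-close} to $A$ if $D_a\le\tau$ and $V_a\le\tau\sqrt B$ for all $a$.

Consider a change of variables $x\mapsto gx$, $A\mapsto gAg^\T$, $A'\mapsto gA'g^\T$, with $g$ invertible and lower triangular. It multiplies the residual $x_a-\beta_ax_{<a}$ by $g_{aa}$, and it sends $S_a$ to $g_{aa}S_ag_{aa}^\T$ and $\beta'_a-\beta_a$ to $g_{aa}(\beta_a'-\beta_a)g_{<a}^{-1}$. So $e_a$, $D_a$ and $V_a$ are invariant.

\begin{lemma}[Stable Estimate]\label{lem:stable}
Let $k\ge1$ be an integer, $\theta>0$, and $n\ge90k^2B\theta^2$. In polynomial time one can compute $\score(X)\in\{0,\dots,k\}$ and, when $\score(X)<k$, a matrix $A(X)\succ0$, with the following properties.
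\begin{enumerate}
\item[(i)] The scores of neighbors differ by at most $2$.
\item[(ii)] If neighbors $X,X'$ both have score below $k$, then $A(X')$ is $(54k\theta^2/n)$-close to $A(X)$.
\item[(iii)] If $A=\frac1n\sum_ix_ix_i^\T\succ0$ and $\nu_A(x_i)\le\theta$ for all $i$, then $\score(X)=0$ and $A(X)=A$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:filter}. Next, set
\[
\Lambda=\ln(6d/\delta),\qquad m=\big\lceil4(\sqrt b+\sqrt{2\Lambda})^2\big\rceil,\qquad\sigma=\sqrt{2B/m},\qquad s=2B .
\]
The procedure $\textsc{Release}(A)$ builds invertible maps $T_1,\dots,T_B$, where $T_a$ acts on the first $a$ blocks and $T_0$ is empty. For $a=1,\dots,B$ it does the following.
\begin{enumerate}
\item Draw $m$ samples from $\cN(0,S_a)$, and let $\hat S_a$ be their empirical second-moment matrix.
\item Let $Y_a=\hat S_a^{-1/2}\beta_aT_{a-1}^{-1}+\sigma G_a$, where $G_a$ is a standard Gaussian matrix.
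\item Define $T_ax_{\le a}=\big(3s\,T_{a-1}x_{<a},\ 3(\hat S_a^{-1/2}x_a-Y_aT_{a-1}x_{<a})\big)$.
\end{enumerate}
It outputs $(18B)^B(T_B^\T T_B)^{-1}$.

\begin{lemma}[Release]\label{lem:release}
With probability at least $1-\delta/2$, $\textsc{Release}(A)$ is an $(18B)^B$-approximation of $A$. If $A'$ is $\tau$-close to $A$ and $\tau\le1/(8\sqrt{\Lambda Bm})$, then for every event $E$,
\[
\Pr[\textsc{Release}(A)\in E]\le e^{1/2}\Pr[\textsc{Release}(A')\in E]+\delta .
\]
\end{lemma}
\begin{proof}
Run the procedure on $A$. Let $\cE$ be the event that $S_a/4\preceq\hat S_a\preceq4S_a$ and $\sigma\|G_a\|\le s$ for all $a$. Since $\sigma(2\sqrt d+\sqrt{2\Lambda})\le s$, Fact~\ref{fact:gauss} gives $\Pr[\cE]\ge1-3Be^{-\Lambda}\ge1-\delta/2$.

\emph{Accuracy.} We show by induction that if the conditions of $\cE$ hold for the first $a$ blocks, then
\begin{equation}\label{eq:invariant}
|x_{\le a}|_A~\le~|T_ax_{\le a}|~\le~(9s)^a\,|x_{\le a}|_A\qquad\text{for all }x .
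\end{equation}
Let $t=|T_{a-1}x_{<a}|$, let $e=e_a(x)$, and let
\[
v=\hat S_a^{-1/2}x_a-Y_aT_{a-1}x_{<a}=\hat S_a^{-1/2}(x_a-\beta_ax_{<a})-\sigma G_aT_{a-1}x_{<a}.
\]
Then $e\le2|v|+2st$ and $|v|\le2e+st$. Since $|T_ax_{\le a}|^2=9s^2t^2+9|v|^2$, we get
\[
t^2+e^2~\le~|T_ax_{\le a}|^2~\le~27s^2t^2+72e^2~\le~(9s)^2(t^2+e^2).
\]
Together with $|x_{\le a}|_A^2=|x_{<a}|_A^2+e^2$, this proves \eqref{eq:invariant}. The case $a=B$ is the first claim.

\emph{Privacy.} The output is a function of the transcript consisting of the Gaussian samples and the $Y_a$. Let $Z$ be the log-likelihood ratio of this transcript under $A$ versus $A'$. It is a sum of one term per sample and one term per $Y_a$. Put $q=4\Lambda$. Since $m\ge8\Lambda$, we have $(q+1)\tau\le1/2$.

Let $1+\xi_j$ be the eigenvalues of $S_a^{-1}S_a'$, so $\sum_j\xi_j^2\le\tau^2$. For the term $Z'$ of one sample, a Gaussian integral gives
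\[
\ln\E e^{qZ'}=\frac12\sum_j\Big((q+1)\ln(1+\xi_j)-\ln\big(1+(q+1)\xi_j\big)\Big)\le\frac{(q+1)^2\tau^2}2\le2q^2\tau^2 .
\]
Here we used $y-y^2\le\ln(1+y)\le y$ for $|y|\le1/2$.

Now condition on the transcript before $Y_a$, and suppose it meets the conditions of $\cE$ so far. The lower bound in \eqref{eq:invariant} says that $\|A_{<a}^{-1/2}T_{a-1}^{-1}\|\le1$. So the two possible means of $Y_a$ differ in Frobenius norm by
\[
\zeta=\big\|\hat S_a^{-1/2}(\beta_a-\beta_a')T_{a-1}^{-1}\big\|_F\le2V_a(A,A')\le2\tau\sqrt B .
\]
The term $Z''$ of $Y_a$ therefore has $\ln\E e^{qZ''}=q(q+1)\zeta^2/2\sigma^2\le2q^2m\tau^2$.

Taking conditional expectations from the last step to the first,
\[
\E[e^{qZ}\mathbf 1_\cE]\le\exp(4q^2Bm\tau^2)\le e^\Lambda .
\]
Hence $\Pr[Z>1/2]\le e^{\Lambda-q/2}+\delta/2\le\delta$, which implies the second claim.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:upper}}

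\begin{proof}
We first take $\eps=1$. For a large constant $C$, let
\[
k=\lceil8\Lambda\rceil,\qquad n=\big\lceil C\Lambda^3(d+d^{3/2}/B)\big\rceil,\qquad\theta^2=4b+18\ln n .
\]
We have $b\le2d/B$, $m\lesssim b\Lambda$ and $\theta^2\lesssim b\Lambda\ln C$. So for large $C$, both $n\ge90k^2B\theta^2$ and $54k\theta^2/n\le1/(8\sqrt{\Lambda Bm})$ hold. The mechanism draws a Laplace variable $\xi$ of scale $4$. If $\score(X)=k$ or $\score(X)+\xi\ge k/2$, it outputs $I$. Otherwise it outputs $\textsc{Release}(A(X))$.

\emph{Privacy.} If one of two neighbors has score $k$, then both have score at least $k-2$. Both runs then output $I$, except with probability $\frac12e^{-(k/2-2)/4}\le\delta$. If both scores are below $k$, the probabilities of each outcome of the test agree within a factor $e^{1/2}$. Lemmas~\ref{lem:stable}(ii) and~\ref{lem:release} then show that the mechanism is $(1,\delta)$-DP.

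\emph{Accuracy.} By triangular invariance, we may take $\Sigma=I$ when studying $A=\frac1n\sum_ix_ix_i^\T$. Apply Gram--Schmidt to the columns of the $n\times d$ data matrix. The result $U$ is uniformly distributed among matrices with orthonormal columns, and $e_a(x_i)^2=n\sum_jU_{ij}^2$, where $j$ ranges over block $a$. Each row of $U$ is distributed as $d$ coordinates of a uniform unit vector in $\mathbb R^n$. So $e_a(x_i)^2$ is $n$ times the ratio of a $\chi^2$ variable with at most $b$ degrees of freedom to one with $n$ degrees of freedom.

By Fact~\ref{fact:gauss}, it exceeds $\theta^2$ with probability at most $n^{-3}+e^{-n/16}$, and there are at most $n^2$ pairs $(i,a)$. The same fact shows that $A$ is a $2$-approximation of $\Sigma$ except with probability $1/n$. So with probability at least $1-3/n\ge1-1/(10d)$, the score is $0$ and $A(X)$ is a $2$-approximation of $\Sigma$. The test and $\textsc{Release}$ then fail with probability at most $\delta/2$ each. The final factor is $2(18B)^B\le(36B)^B$.

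For general $\eps$, run this mechanism on a uniformly random subset of $n$ out of $\lceil2n/\eps\rceil$ samples, and apply Fact~\ref{fact:sub}.
\end{proof}

\appendix

\section{Omitted proofs}

\subsection{Omitted material from Section~\ref{sec:mech}}\label{app:filter}

Deleting points can only increase $|x|_A$, but it can move $\nu_A(x)$ in either direction. The next lemma controls this effect.

\begin{lemma}\label{lem:delete}
Let $A\succ0$ and $A'=A-\frac1n\sum_{j\in J}x_jx_j^\T$. Suppose that $|J|\le k$, that $|x_j|_A\le\omega$ and $\nu_A(x_j)\le\nu$ for all $j\in J$, and that $k\omega^2/n\le\eta\le1/4$. Then $(1-\eta)A\preceq A'\preceq A$ and $(1-\eta)S_a\preceq S_a'\preceq S_a$. Moreover,
\[
D_a(A,A')\le2k\nu^2/n,\qquad V_a(A,A')\le2k\nu\omega/n,
\]
and every $x$ with $|x|_A\le\omega$ satisfies
\[
\nu_A(x)\le\nu_{A'}(x)+2\eta\nu,\qquad\nu_{A'}(x)\le(1+\eta)\big(\nu_A(x)+2\eta\nu\big).
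\]
\end{lemma}
\begin{proof}
By invariance, take $A=I$ and write $A'=I-P$. Then $0\preceq P\preceq\eta I$. The first two claims follow, since Schur complements are monotone. We also have $\|P_{aa}\|_F\le k\nu^2/n$ and $\|P_{a,<a}\|_F\le k\nu\omega/n$. The bounds on $V_a$ and $D_a$ follow from
\[
\beta_a'=-P_{a,<a}(I-P_{<a})^{-1},\qquad S_a'=I-P_{aa}-P_{a,<a}(I-P_{<a})^{-1}P_{<a,a}.
\]
Finally, $|\beta_a'x_{<a}|\le2k\nu\omega^2/n\le2\eta\nu$, and the eigenvalues of $(S_a')^{-1/2}$ lie in $[1,1+\eta]$. This gives the last two inequalities.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
For $U\subseteq[n]$, let $A_U=\frac1n\sum_{i\in U}x_ix_i^\T$. Call $U$ \emph{$t$-good} if $A_U\succ0$ and $\nu_{A_U}(x_i)\le t$ for all $i\in U$. The \emph{filter at level $t$} starts from $U=[n]$ and repeatedly applies the first applicable rule below.
\begin{enumerate}
\item If $A_U$ is singular, fail. If $U$ is $t$-good, return $U$.
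\item If some $i\in U$ has $|x_i|_{A_U}>\sqrt B\,t$, delete one such $i$.
\item Delete an $i\in U$ that maximizes $\nu_{A_U}(x_i)$.
\end{enumerate}
For $\ell=0,\dots,k$, let $\theta_\ell=(1+1/k)^\ell\theta\le3\theta$. Let $r_\ell(X)$ be the number of deletions at level $\theta_\ell$, with $r_\ell(X)=\infty$ upon failure. Define
\[
\score(X)=\min\Big\{k,\ \min_\ell\big(\ell+r_\ell(X)\big)\Big\}.
\]
If the score is below $k$, let $A(X)=A_U$ for the set $U$ returned at the first minimizing level. Property (iii) is immediate. Below we use Lemma~\ref{lem:delete} with $\eta=1/(10k)$. This is valid whenever $\omega\le3\sqrt B\,\theta$, by the assumption on $n$.

\emph{Property (i).} Let $X'$ differ from $X$ at index $j$. We may assume that $\score(X)=\ell+r_\ell(X)<k$, with returned set $U$. Put $U^\circ=U\setminus\{j\}$. By Lemma~\ref{lem:delete}, $U^\circ$ is $t^\circ$-good for
\[
t^\circ=(1+\eta)(1+2\eta)\theta_\ell~\le~(1-2\eta)\theta_{\ell+1}.
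\]
We claim that the filter at level $\theta_{\ell+1}$, run on $X'$, never deletes a member of $U^\circ$. Suppose its current set is $U'\supseteq U^\circ$. Then $|U'\setminus U^\circ|\le k$ and $A_{U'}\succeq A_{U^\circ}\succ0$, so the filter does not fail. For $i\in U^\circ$ we have $|x_i|_{A_{U'}}\le|x_i|_{A_{U^\circ}}\le\sqrt B\,\theta_{\ell+1}$, so rule 2 does not delete $i$.

If rule 3 is reached, then all points of $U'$ have $A_{U'}$-norm at most $\omega=\sqrt B\,\theta_{\ell+1}$, and the maximum $\nu$ of $\nu_{A_{U'}}$ over these points exceeds $\theta_{\ell+1}$. For $i\in U^\circ$, Lemma~\ref{lem:delete} gives
\[
\nu_{A_{U'}}(x_i)\le t^\circ+2\eta\nu<\nu .
\]
So $i$ is not a maximizer, which proves the claim. Consequently $r_{\ell+1}(X')\le r_\ell(X)+1$, and $\score(X')\le\score(X)+2$. The reverse inequality follows by symmetry.

\emph{Property (ii).} Let $U,U'$ be the sets defining $A=A(X)$ and $A'=A(X')$. Let $A^\circ$ be the matrix of the set $(U\cap U')\setminus\{j\}$. This set arises from either of the two $3\theta$-good sets by at most $k$ deletions. By Lemma~\ref{lem:delete}, $A^\circ$ is $\tau_0$-close to both $A$ and $A'$, where $\tau_0=18k\theta^2/n$. The same lemma gives $S_a'\preceq\frac{10}9S_a^\circ\preceq\frac{10}9S_a$ and $A\preceq\frac{10}9A^\circ\preceq\frac{10}9A'$. Passing from the norms of $A'$ to those of $A$ therefore costs a factor of at most $10/9$. By the triangle inequality, $A'$ is $3\tau_0$-close to $A$.
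\end{proof}

\subsection{Omitted material from the introduction}\label{app:cor}

We use the formula
\begin{equation}\label{eq:KL}
2\,\mathrm{KL}\big(\cN(0,\Sigma)\,\|\,\cN(0,Q)\big)=\tr(Q^{-1}\Sigma)-d+\ln\frac{\det Q}{\det\Sigma}=\sum_i(e^{\mu_i}-1-\mu_i).
\end{equation}
Each summand is nonnegative and at least $|\mu_i|-1$.

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
\emph{Parts (b) and (c).} If $\sum_i\mu_i^2\le\alpha^2$, then $Q$ is $\alpha\sqrt{2/d}$-accurate. If the KL divergence is at most $\alpha d$, then $Q$ is $(4\alpha+1)$-accurate by \eqref{eq:KL}. Theorem~\ref{thm:lower} gives both lower bounds. Conversely, an $e^{\alpha/\sqrt d}$-approximation has Fisher--Rao error at most $\alpha$. An $e^\alpha$-approximation, multiplied by $e^\alpha$, has every $\mu_i\in[-2\alpha,0]$, and hence KL error at most $\alpha d$.

\emph{Part (a), upper bound.} Let $Q$ be a $\sqrt K$-approximation, and let $\Pi$ project onto its top $r$ eigenvectors. Then
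\[
\tr((I-\Pi)\Sigma)\le\sqrt K\sum_{i>r}\lambda_i(Q)\le K\sum_{i>r}\lambda_i(\Sigma).
\]
For small $c$, the range of $K$ forces $d$ to be so large that the mechanism of Theorem~\ref{thm:upper} succeeds with probability at least $1-c$.

\emph{Part (a), lower bound.} Suppose $n$ samples suffice for every rank. Let $R=100\ln K$ and $L=10^5$. For small $c$ we have $R\le\sqrt d/24$, and $d$ exceeds any given constant. Draw $\Sigma=e^H$ as in \eqref{eq:prior}, and put $h_i=\lambda_i(H)$ and $r_j=\lfloor jd/L\rfloor$. On disjoint sets of $n$ samples, compute projections $\Pi_j$ of rank $r_j$ for $0<j<L$, and let $\Pi_0=0$. Output the matrix $Q$ defined by
\[
Q^{-1}=\frac1L\sum_{j=0}^{L-1}\frac{I-\Pi_j}{t_j},\qquad t_j=K\exp\big(\E h_{r_j+1}+R/100\big).
\]
The $t_j$ do not depend on the data, so this is $(\eps,\delta)$-DP.

Each $h_i$ is a $1$-Lipschitz function of $H$ in Frobenius norm. By the Gaussian Poincar\'e inequality, its variance is at most $1/\gamma=6400R^2/d$. Combine Chebyshev's inequality with \eqref{eq:range}, and take $c$ small. With probability at least $1/2$, all the projections meet their guarantees, $\|H\|\le640R$, and
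\[
K\lambda_{r_j+1}(\Sigma)~\le~t_j~\le~Ke^{R/50}\lambda_{r_j+1}(\Sigma)\qquad\text{for all }j<L .
\]
On this event $\tr((I-\Pi_j)\Sigma)\le dt_j$, so $\tr(Q^{-1}\Sigma)\le d$. Since $Q^{-1}\succeq(I-\Pi_j)/Lt_j$, we also have $\lambda_i(Q)\le Lt_j$ for $i>r_j$. Apply this bound to the at most $2d/L$ indices $i\in(r_j,r_{j+1}]$, and sum over $j$:
\[
\ln\frac{\det Q}{\det\Sigma}~\le~d\ln(LK)+\frac{dR}{50}+\frac{2d}L(h_1-h_d)~\le~\frac{dR}{10}.
\]
By \eqref{eq:KL}, at most $dR/(10(R-1))\le d/2$ of the $|\mu_i|$ exceed $R$. Proposition~\ref{prop:avg} now gives $Ln\ge d^{3/2}/(13000\eps R)$.
\end{proof}

\paragraph{The non-private bound $n\ge d$.}
Suppose $n<d$, and let $\Sigma_t=I-(1-t)vv^\T$ for a uniformly random unit vector $v$. The law of the data is rotation invariant, so its Gram matrix is sufficient for $t$. That matrix has the form $M+tgg^\T$, where $M$ is an $n\times n$ Wishart matrix with $d-1$ degrees of freedom and $g$ is an independent Gaussian vector. Since $M$ has a density, this law converges in total variation as $t\to0$. For small $t$, no test can therefore distinguish $\Sigma_t$ from $\Sigma_{t/K^3}$ with probability $2/3$. The least eigenvalue of a $K$-approximation would be such a test.

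\section{Mathematical Background}\label{app:background}

\subsection{Results from Geometry}

\begin{fact}[\citealp{Gaf54}]\label{fact:stokes}
Let $Y$ be a smooth vector field on a complete Riemannian manifold. If $|Y|$ and $\dv Y$ are integrable, then $\dv Y$ integrates to zero.
\end{fact}

\begin{fact}[{\citealp[Thm.~3.2.17]{Mui82}; \citealp[Ch.~II, \S3]{Hel84}}]\label{fact:polar}
Write $\Sigma=e^H$ and $H=O\operatorname{diag}(\mu)O^\T$ with $O$ orthogonal. Up to constants, Lebesgue measure on $H$ is $\prod_{i<j}|\mu_{ij}|\,d\mu\,dO$, and the volume measure of the metric in Section~\ref{sec:prior} is $\prod_{i<j}\sinh(|\mu_{ij}|/2)\,d\mu\,dO$. If $F(\Sigma)=f(\mu)$ is smooth and $f$ is symmetric, then wherever the $\mu_i$ are distinct,
\[
\overline{\nabla F}=O\operatorname{diag}(\partial_1f,\dots,\partial_df)O^\T,\qquad
\Delta F=\sum_i\partial_i^2f+\frac12\sum_{i\ne j}\coth\Big(\frac{\mu_{ij}}2\Big)\partial_if .
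\]
\end{fact}

\subsection{Results from Probability and Privacy}

\begin{fact}[\citealp{DS01,LM00}]\label{fact:gauss}
Let $G$ be a $u\times v$ standard Gaussian matrix with $u\ge v$, and let $t>0$. Then $\E\|G\|\le\sqrt u+\sqrt v$. Each of the events $\|G\|\ge\sqrt u+\sqrt v+t$ and $\sigma_{\min}(G)\le\sqrt u-\sqrt v-t$ has probability at most $e^{-t^2/2}$. Also $\Pr[\chi_u^2\ge2u+3t]\le e^{-t}$ and $\Pr[\chi_u^2\le u/2]\le e^{-u/16}$.
\end{fact}

\begin{fact}[\citealp{BBG18}]\label{fact:sub}
Running a $(1,\delta)$-DP mechanism on a uniformly random subset of $n$ out of $N$ samples is $\big(\ln(1+(e-1)n/N),\ \delta n/N\big)$-DP.
\end{fact}

\end{document}
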